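\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\df}{\operatorname{def}}

\begin{document}

\title[Finite groups of bounded deficiency]
{Finite groups of bounded deficiency with many generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Golod and Shafarevich, the number of generators of a
finite $p$-group is bounded in terms of its deficiency. We show that no such
bound exists for finite groups in general. There are finite groups which need
arbitrarily many generators, and which have presentations with at most $110$
more relations than generators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
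\subsection{Main statement}

Let $G$ be a finite group, and $d(G)$ the least size of a generating set. The
deficiency $\df(G)\geq 0$ is the minimum of $|R|-|X|$ over all finite
presentations $\langle X\mid R\rangle$ of $G$. For a non-trivial $p$-group,
the theorem of Golod and Shafarevich \cite{GS}, in the form due to Gasch\"utz
and Vinberg, gives
$$\df(G)>\tfrac14 d(G)^2-d(G).$$

The problem we consider is whether $d(G)$ is bounded by some function of
$\df(G)$ for all finite groups. Its best known case is that of deficiency
zero, studied since the work of B.H.Neumann \cite{Neu}. There J.Mennicke
\cite{Men} found examples with $d(G)=3$, and none is known with $d(G)\geq4$
(see \cite{JR}, \cite{CW}). We solve the general problem in the negative:

\begin{thm}\label{main}
For every integer $d$ there is a finite group $G$ such that
$$d(G)\geq d\qquad\text{and}\qquad \df(G)\leq 110.$$
One can take for $G$ an extension of a direct power of a simple group
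$\Omega^+_{2n}(2^f)$ by a cyclic group of order $f$.
\end{thm}

We have not tried to optimize the constant. The special case of deficiency
zero is not settled by our method, and remains open.

Let us compare this with what was known. For every finite-dimensional
$G$-module $V$ over a field, the dimensions $h^i$ of the cohomology groups
satisfy
$$h^2(G,V)-h^1(G,V)+h^0(G,V)\leq(\df(G)+1)\dim V.$$
Inequalities of this type govern relation modules and profinite presentations
(see \cite{GK}, \cite{Lub}). They do not bound $d(G)$: by the K\"unneth
formula, all the direct powers of $SL_2(5)$ satisfy them with $0$ in place of
$\df(G)$. The difficulty is to find abstract presentations which are nearly
as small as cohomology allows. The closest earlier result known to us is due
to M.Bridson \cite{Bri}: if $Q$ is finitely presented and
$H_1(Q,\mathbb Z)=H_2(Q,\mathbb Z)=0$, then $Q^N$ has a presentation with
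$O(\log^3N)$ relations. For finite $Q$ this gives groups with
$\df(G)=O(d(G)^3)$.

Our proof starts from the bounded presentations of simple groups of
R.Guralnick, W.Kantor, M.Kassabov and A.Lubotzky \cite{GKKL}. The device of
obtaining commuting elements as powers of a single generator is also used
there. The construction of a ring from commutation relations in \S\ref{rings}
is a variant of classical computations in Steinberg groups, in the spirit of
S.Krsti\'c and J.McCool \cite{KM}.

In part \ref{gen} we add to a fixed finite group $H$ many generators, with one
relation each, so as to obtain a group with at least $|H|^d$ homomorphisms to
$H$. We also show how to merge many commutation relations into one. Part
\ref{coord} translates questions on root subgroups into questions on rings. In
part \ref{fin} we prove that thirty further relations make the group finite,
while preserving all these homomorphisms.

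\section{Generators and relations}\label{gen}

\subsection{Notations}

\subsubsection{Groups}
We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$, so that
\begin{equation}\label{comm}
[x,gh]=[x,h][x,g]^h,\qquad [gh,x]=[g,x]^h[h,x].
\end{equation}

\subsubsection{Numerical data}\label{num}
Fix $d\geq1$. Let $s\geq10$ be an integer, and put $n=10s$ and $m=4dn$. We cut
$[n]=\{1,\dots,n\}$ into consecutive intervals $I_1,\dots,I_{10}$ of length
$s$. At finitely many places we will need a quantity $O(s\log s)$, whose
implied constant depends only on $d$, to be at most $s^2$. We take $s$ large
enough for this.

Next choose $L\geq2m^2n^2$ so that there are $2m$ distinct primes
$\ell_1,\dots,\ell_{2m}$ between $L$ and $2L$. Put
$$f'=\ell_1\cdots\ell_m,\qquad f''=\ell_{m+1}\cdots\ell_{2m},\qquad
f=f'f'',\qquad q=2^f.$$
Let $F=\mathbb F_q$, and let $F'$, $F''$ be its subfields of degrees $f'$,
$f''$ over $\mathbb F_2$. A prime divisor of $q-1$ is congruent to $1$ modulo
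some $2\ell_k$, hence does not divide $f$. Moreover
$(q-1)/|F'^*|\equiv f''$ modulo $|F'^*|$, and similarly for $F''$. Therefore
$$F^*=F'^*\times F''^*\times Z,$$
where the three factors have pairwise coprime orders, and
$|Z|\geq2^{f-f'-f''}\geq q^{1/2}$.

By Zsigmondy's theorem \cite{Zsi}, for every odd $t>1$ there is a prime modulo
which $2$ has order $t$. For $i\in[n]$ take such a prime for each of
$t=\ell_i,\ f'/\ell_i,\ \ell_{m+i},\ f''/\ell_{m+i}$, and let
$\zeta_i\in F'^*F''^*$ have as its order the product of these four primes. The
orders of the $\zeta_i$ are pairwise coprime, and $\mathbb F_2[\zeta_i]=F$. In
particular:
\begin{equation}\label{span}
\text{the differences of powers of $\zeta_i$ generate the additive group $F$.}
\end{equation}

\subsubsection{Convention}
An \emph{index} is an element of $\pm[n]$. When indices label matrix entries
or root elements, \emph{different letters always stand for indices with
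different absolute values}.

\subsubsection{The orthogonal group}
Let $S=\Omega_{2n}^+(F)$ be the simple group generated by the matrices
$$e_{ij}(\lambda)=e_{-j,-i}(\lambda)=1+\lambda(E_{ij}+E_{-j,-i}),
\qquad\lambda\in F.$$
We put $e_{ij}=e_{ij}(1)$ and $X_{ij}=e_{ij}(F)$. Then
$[e_{ij}(\lambda),e_{jk}(\mu)]=e_{ik}(\lambda\mu)$, and $X_{ij}$ commutes with
$X_{kl}$, $X_{ik}$, $X_{kj}$ and $X_{i,-j}$. By Steinberg's theorem
(\cite{St}, \S6, Theorem 9) these relations, together with additivity in
$\lambda$ and $e_{ij}(\lambda)=e_{-j,-i}(\lambda)$, form a presentation of $S$.

For $J\subset[n]$, let $S_J$ be generated by the $X_{ij}$ with $i,j\in\pm J$.
The element $w_{ij}=e_{ij}e_{ji}e_{ij}$ is the matrix of the permutation
$(i,j)(-i,-j)$. Those with $i,j\in\pm J$ generate the group $W_J$ of signed
permutations of $J$ with an even number of sign changes.

Let $h_i(\lambda)$ be the diagonal matrix with entries $\lambda$ at $i$,
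$\lambda^{-1}$ at $-i$, and $1$ elsewhere. It lies in $S_{\{|i|,|l|\}}$ for any
$l$. For $i\in[n]$ put $c_i=h_i(\zeta_i)$, and let $c=c_1\cdots c_n$. Each
$c_i$ is a power of $c$.

Let $w$ be the matrix of the permutation $i\mapsto-i$. It inverts every
$h_i(\lambda)$. Calling \emph{blocks} the sets $\{1,2\},\{3,4\},\dots$, we have
\begin{equation}\label{w}
w=\prod_{\text{blocks }\{i,l\}}w_{il}\,w_{i,-l}.
\end{equation}

Finally let $H=S\rtimes\langle\varphi\rangle$, where $\varphi$ has order $f$
and $g^\varphi$ is obtained by squaring the entries of $g$. Then
$|H|\leq fq^{2n^2-n}\leq q^{2n^2}$. By \cite{GKKL}, Theorem A, every finite
simple group of Lie type, other than a Ree group ${}^2G_2$, has a presentation
with $2$ generators and at most $80$ relations. So $H$ has a presentation with
$3$ generators and at most $83$ relations.

\subsection{Definition}

Let $Y=\{y_1,\dots,y_m\}$ be a set of new letters, and
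$$\Gamma_0=\langle H,\ Y\mid y^\varphi=w\,w^y\ \text{ for } y\in Y\rangle.$$
For $z=(z_{ki})\in Z^{m\times n}$ there is a homomorphism
$\pi_z:\Gamma_0\to H$ which is the identity on $H$ and sends $y_k$ to
$c\prod_{i\in[n]}h_i(z_{ki})$. Indeed, if $y$ is such a matrix, both sides of
the relation are equal to $y^2$.

\begin{defi}
A quotient $\Gamma$ of $\Gamma_0$ is \emph{admissible} if all the $\pi_z$
factor through it. It has \emph{cost} $\kappa$ if the kernel of
$\Gamma_0\to\Gamma$ is the normal closure of $\kappa$ elements.
\end{defi}

An admissible group contains $H$. We keep the same names for elements when
passing to a quotient.

\begin{lem}\label{count}
If $G$ is finite and admissible of cost $\kappa$, then $d(G)\geq d$ and
$\df(G)\leq80+\kappa$.
\end{lem}

\begin{proof}
The $\pi_z$ are distinct, so
$|H|^{d(G)}\geq|Z|^{mn}\geq q^{2dn^2}\geq|H|^d$. Moreover $G$ has a
presentation with $3+m$ generators and at most $83+m+\kappa$ relations.
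\end{proof}

\begin{lem}\label{y}
For $y\in Y$ we have $y^w=y^{-1}$, $y^\varphi=y^2$ and $y^{q-1}=1$ in
$\Gamma_0$.
\end{lem}

\begin{proof}
The product of involutions $ww^y$ is inverted by $w$. Since $\varphi$ commutes
with $w$, so is $y$. Hence $y^\varphi=(y^{-1})^wy=y^2$, and $\varphi^f=1$ gives
$y^q=y$.
\end{proof}

\subsection{Diagonal matrices}

\begin{prop}\label{labels}
There is an admissible group $\Gamma_1$ of cost $2$ in which every $y\in Y$
commutes with every $c_i$.
\end{prop}

\begin{proof}
The factors in \eqref{w} lie in pairwise commuting copies of $SL_2(F)$. The
diagonal map $SL_2(F)\to S$ commutes with $\varphi$ and sends an involution of
$SL_2(\mathbb F_2)$ to $w$. Restricting it to a Borel subgroup, we identify the
group of affine maps $x\mapsto\theta x+\beta$ of $F$ with a subgroup of $S$,
compatibly with $\varphi$, in such a way that $w$ is the translation by $1$.

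For $1\leq k\leq m$, let $K_k\subset F$ be the subfield of degree
$\ell_{m+k}$, and let $\psi_k\in\langle\varphi\rangle$ have order $\ell_{m+k}$.
Choose an affine map $g_k$ over $K_k$ whose slope $\theta$ generates $K_k^*$,
and such that $g_k\{0,1\}$ is disjoint from $\{0,1\}$. We claim that
$$w\in D_k:=\langle\psi_k,\ g_k\psi_kg_k^{-1}\rangle.$$
This group acts on $K_k$ by semi-affine maps. It has no fixed point, since the
fixed set of $\psi_k$ is $\{0,1\}$. It contains the affine map
$g_k\psi_kg_k^{-1}\psi_k^{-1}$, whose slope $\theta/\psi_k(\theta)$ again
generates $K_k^*$. If $D_k$ contained no non-trivial translation, its affine
maps would form a cyclic normal subgroup with a unique fixed point, and $D_k$
would fix that point. So $D_k$ contains one such translation, hence all of
them.

Write $y_k'$ and $c'$ for the components of $y_k$ and $c$ of order dividing
$|F'^*|$, and put $r_k=y_k'c'^{-1}$. All the $\pi_z$ kill $r_k$. By Lemma
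\ref{y}, $r_k$ commutes with $\varphi^{f'}$, hence with
$\psi_1,\dots,\psi_m$. We impose the relation
$$r_1^{g_1}r_2^{g_2}\cdots r_m^{g_m}=1.$$
All the factors but the $k$-th commute with $\psi_k$, so the $k$-th does too.
Thus $r_k$ commutes with $D_k$, and in particular with $w$. This reads
$y_k'^{-1}c'=y_k'c'^{-1}$, or $y_k'^2=c'^2$. The orders being odd, $y'_k=c'$.

A second relation does the same for the components of order dividing
$|F''^*|$. Then $c$, and so each $c_i$, is a power of each $y_k$.
\end{proof}

From now on $\Gamma$ denotes an admissible quotient of $\Gamma_1$.

\subsection{Merging of relations: statement}

Let $(A,B)$ be one of the five pairs $(I_{2\nu-1},I_{2\nu})$,
$1\leq\nu\leq5$.

\begin{defi}
A homomorphism $u$ from the additive group $F$ to $\Gamma$ has \emph{weight}
$a\in A\cup B$ if $u(F)$ commutes with $c_j$ for all $j\in A\cup B$ other than
$a$, and if $u(\lambda)^{c_a}=u(\zeta_a^{\epsilon}\lambda)$ for some sign
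$\epsilon$ and all $\lambda$.
\end{defi}

\begin{prop}\label{merge}
For each $(a,b)\in A\times B$ let $u_{ab}$ have weight $a$ and $v_{ab}$ have
weight $b$. Then the normal closure of all the subgroups
$[u_{ab}(F),v_{ab}(F)]$ is the normal closure of a single element.
\end{prop}

\begin{rem}
We use this as follows. We are given at most $s^2$ requirements of the form
$[u(F),v(F)]=1$, in each of which the pair $(a,b)$ may be chosen freely. We
allot distinct pairs to them, and take trivial homomorphisms for the unused
pairs. One relation then imposes all the requirements. If they hold after
applying any $\pi_z$, the quotient is again admissible.
\end{rem}

The next lemma splits one such requirement into several.

\begin{lem}\label{par}
Let $u_\alpha,v_\alpha:F\to\Gamma$ be finitely many homomorphisms such that
the groups $P_\alpha=\langle u_\alpha(F),v_\alpha(F)\rangle$ commute pairwise.
Suppose that for each $\alpha$ there are a generator $\zeta$ of the field $F$
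and an element $t$, centralizing $P_\beta$ for all $\beta\neq\alpha$, such that
$u_\alpha(\lambda)^t=u_\alpha(\zeta\lambda)$ and
$v_\alpha(\mu)^t=v_\alpha(\zeta\mu)$. If $\prod u_\alpha(\lambda)$ commutes
with $\prod v_\alpha(\mu)$ for all $\lambda,\mu$, then
$[u_\alpha(F),v_\alpha(F)]=1$ for all $\alpha$.
\end{lem}

\subsection{Merging of relations: proof}

\begin{proof}[Proof of Proposition \ref{merge}]
Put $Q_b=\prod_a u_{ab}(1)^{v_{ab}(1)}$, all products being taken in increasing
order. The relation
$$\prod_bQ_b=\prod_b\prod_au_{ab}(1)$$
follows from the vanishing of the commutators. Conversely, assume it holds, and
fix $b$. The right hand side and the $Q_{b'}$ for $b'\neq b$ commute with
$c_b$, hence so does $Q_b$. With $u_a=u_{ab}$, $v_a=v_{ab}(1)$ and
$v_a'=v_a^{c_b}$, this reads
$$\prod_au_a(1)^{v_a}=\prod_au_a(1)^{v'_a}.$$

We show by induction on $a$ that $u_a(\lambda)^{v_a}=u_a(\lambda)^{v_a'}$ for
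all $\lambda\in F$. After cancelling the earlier factors we get
$u_a(1)^{v_a}=u_a(1)^{v'_a}g$, where $g$ is a word in the later factors and so
commutes with $c_a$. Conjugating by powers of $c_a$ gives
$u_a(\lambda)^{v_a}=u_a(\lambda)^{v'_a}g$ for all
$\lambda\in\langle\zeta_a\rangle$. If we multiply one such equality by the
inverse of another, $g$ disappears, and \eqref{span} completes the induction.

Thus $v_a'v_a^{-1}=v_{ab}(\zeta_b^{\pm1}-1)$ centralizes $u_{ab}(F)$. So do its
conjugates under the powers of $c_b$, and these generate $v_{ab}(F)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{par}]
The product over $\alpha$ of the $[u_\alpha(\lambda),v_\alpha(\mu)]$ is
trivial. So for fixed $\alpha$ the element
$\gamma(\lambda,\mu)=[u_\alpha(\lambda),v_\alpha(\mu)]$ lies in the group
generated by the other $P_\beta$, and commutes with $P_\alpha$ and with $t$.
Hence $\gamma$ is biadditive, and
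$\gamma(\zeta\lambda,\mu)=\gamma(\lambda,\zeta^{-1}\mu)$. If $M$ is the minimal
polynomial of $\zeta$ over $\mathbb F_2$, we get
$$1=\gamma(M(\zeta)\lambda,\mu)=\gamma(\lambda,M(\zeta^{-1})\mu).$$
But $M(\zeta^{-1})\neq0$, because $F$ has no automorphism of order $2$. So
$\gamma$ is trivial.
\end{proof}

\section{Coordinates}\label{coord}

\subsection{Definition}

In this part $J$ is a subset of $[n]$ containing $I_1\cup\dots\cup I_5$, and
all indices lie in $\pm J$.

\begin{defi}
A \emph{coordinate} $r$ on $J$ is a family of elements $e_{ij}(r)\in\Gamma$ of
square $1$, with $\sigma e_{ij}(r)\sigma^{-1}=e_{\sigma i,\sigma j}(r)$ for
$\sigma\in W_J$, such that:
\begin{itemize}
\item[(C1)] $e_{ij}(r)$ commutes with $e_{kl}$, $e_{ik}$ and $e_{kj}$;
\item[(C2)] $[e_{ij}(r),e_{jk}]=e_{ik}(r)=[e_{ij},e_{jk}(r)]$.
\end{itemize}
Two coordinates $r,r'$, possibly equal, are \emph{compatible} if $e_{ij}(r)$
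commutes with $e_{kl}(r')$.
\end{defi}

Thanks to the action of $W_J$, a coordinate is determined by any one of its
members, and compatibility can be checked on a single quadruple of indices.

The elements of $F$ are coordinates, which we call constants. A coordinate is
\emph{regular} if it is compatible with the constants, and if each $\pi_z$
sends it to a constant. If $r$ is a coordinate, so are $\varphi(r)$ and
$\bar r$, defined by
$$e_{ij}(\varphi(r))=e_{ij}(r)^\varphi,\qquad e_{ij}(\bar r)=e_{-j,-i}(r).$$

\subsection{Rings of coordinates}\label{rings}

\begin{lem}\label{ring}
(i) If $r$ and $r'$ are compatible, then $e_{ij}(r)$ commutes with
$e_{ik}(r')$, $e_{kj}(r')$ and $e_{ij}(r')$.

(ii) Let $\mathcal C\supset F$ be a set of regular coordinates, any two of
which, equal or not, are compatible. Then $\mathcal C$ generates a ring $R$ of
pairwise compatible regular coordinates, with the operations
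$$e_{ij}(r+r')=e_{ij}(r)e_{ij}(r'),\qquad e_{ik}(rr')=[e_{ij}(r),e_{jk}(r')].$$
\end{lem}

\begin{proof}
(i) We have $e_{ij}(r)=[e_{il},e_{lj}(r)]=[e_{il}(r),e_{lj}]$. The element
$e_{ik}(r')$ commutes with both entries of the first commutator, and
$e_{kj}(r')$ with both entries of the second. Using the latter case, we see
that $e_{ij}(r')$ commutes with both entries of the first.

(ii) By (i), the sum of two elements of $\mathcal C$ is a coordinate,
compatible with $\mathcal C$ and with itself. For the product, let
$\alpha=e_{ij}(r)$, $\beta=e_{jl}$ and $\gamma=e_{lk}(r')$. Then $\alpha$
commutes with $\gamma$, and $[\beta,\alpha]$ with $[\beta,\gamma]$. By
\eqref{comm},
$[\beta,\gamma]^\alpha=[\beta[\beta,\alpha],\gamma]
=[\beta,\gamma][[\beta,\alpha],\gamma]$, that is,
\begin{equation}\label{assoc}
[[\beta,\gamma],\alpha]=[[\beta,\alpha],\gamma].
\end{equation}
So $[e_{ij}(r),e_{jk}(r')]^{-1}=[e_{il}(r),e_{lk}(r')]$. Comparing three
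middle indices, we see that this commutator has square $1$ and does not depend
on the middle index. This defines a $W_J$-equivariant family $rr'$.

For $r''\in\mathcal C$, the element $e_{ik}(rr')$ commutes with $e_{jl}(r'')$,
$e_{il}(r'')$ and $e_{lk}(r'')$, as one sees by choosing a new middle index.
This gives (C1) and compatibility with $\mathcal C$, and hence compatibility of
$rr'$ with itself. Now \eqref{comm} gives
\begin{align*}
e_{ik}(rr')^{e_{kl}}&=[e_{ij}(r),e_{jl}(r')e_{jk}(r')]=e_{ik}(rr')e_{il}(rr'),\\
e_{ik}(rr')^{e_{li}}&=[e_{ij}(r)e_{lj}(r),e_{jk}(r')]=e_{ik}(rr')e_{lk}(rr'),
\end{align*}
which is (C2). We can therefore adjoin sums and products to $\mathcal C$
repeatedly, and regularity is preserved. In the resulting set, distributivity
follows from \eqref{comm}. Associativity follows from \eqref{assoc}, whose proof
now applies to $\beta=e_{jl}(r'')$.
\end{proof}

The maps $\varphi$ and $\pi_z$ respect sums and products, and $r\mapsto\bar r$
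respects sums and reverses products. Passing to an admissible quotient of
$\Gamma$ replaces $R$ by a quotient ring.

For a unit $u$ of $R$ put $w_{il}(u)=e_{il}(u)e_{li}(u^{-1})e_{il}(u)$.
Conjugating by the three factors in turn, we find
\begin{equation}\label{weyl}
e_{ij}(r)^{w_{il}(u)}=e_{lj}(u^{-1}r),\qquad e_{ji}(r)^{w_{il}(u)}=e_{jl}(ru).
\end{equation}
Since $h_i(\eta^2)=w_{il}(\eta)w_{il}\,w_{i,-l}(\eta)w_{i,-l}$ for
$\eta\in F^*$, it follows that $h_i(\lambda)$ centralizes $e_{jk}(r)$, and that
\begin{equation}\label{torus}
e_{ij}(r)^{h_i(\lambda)}=e_{ij}(\lambda^{-1}r),\qquad
e_{ji}(r)^{h_i(\lambda)}=e_{ji}(r\lambda).
\end{equation}

\subsection{Relations between coordinates}

\subsubsection{Group theoretic part}

A \emph{row} is a list of at most $s$ regular coordinates, in which any two
terms in different positions are compatible. Two rows are compatible if each
term of the one is compatible with each term of the other.

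\begin{lem}\label{impose}
Each of the following can be achieved in an admissible quotient of $\Gamma$ by
adding one relation:

(i) to make at most $s^2$ given pairs of rows compatible;

(ii) to kill at most $s^2$ given coordinates, each of which lies in some ring
as in Lemma \ref{ring}.
\end{lem}

\begin{proof}
We apply Proposition \ref{merge} with $(A,B)=(I_1,I_2)$. Fix
$i,i',k,k'\in I_5$.

(i) Completing them with zeros, write the rows of a pair as $(r_j)_{j\in I_3}$
and $(r'_l)_{l\in I_4}$. Put
$$u(\lambda)=e_{ai}(\lambda)^{\prod_je_{ij}(r_j)},\qquad
v(\mu)=e_{bi'}(\mu)^{\prod_le_{i'l}(r'_l)}.$$
These have weights $a$ and $b$, and their images under each $\pi_z$ commute.
Suppose that $u(1)$ commutes with $v(1)$. We have
$u(1)=e_{ai}\prod_je_{aj}(r_j)$, so $[u(1),e_{jk}]=e_{ak}(r_j)$ by Lemma
\ref{ring} (i). As $e_{jk}$ commutes with $v(1)$, so does $e_{ak}(r_j)$. This
element then commutes with $[v(1),e_{lk'}]=e_{bk'}(r'_l)$.

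(ii) For a given coordinate $\rho$ take $u(\lambda)=e_{ai}(\lambda)$ and
$v(\mu)=e_{ib}(\rho\mu)$, whose commutator is $e_{ab}(\lambda\rho\mu)$. Here it
is understood that $\pi_z(\rho)=0$ for all $z$. This is the condition for the
quotient to be admissible, and we check it whenever (ii) is used.
\end{proof}

\subsubsection{Algebraic part}

\begin{lem}\label{one}
Let $R$ be an $F$-algebra, with $F$ central, and let $\varphi$ be a ring
automorphism of $R$ with $\varphi^f=1$ which acts on $F$ by squaring. Suppose
that $R$ is generated by at most $mn$ elements $x$ satisfying
$\varphi(x)=x^2$. Then the commutator ideal of $R$ is generated, as a
$\varphi$-stable two-sided ideal, by one element.
\end{lem}

\begin{proof}
Let $x,x'$ be two of the generators. Since $x^q=x$, we can write
$x=\sum_{\lambda\in F}\lambda p_\lambda$, where the $p_\lambda\in F[x]$ are
orthogonal idempotents with sum $1$. They are fixed by $\varphi$, which acts on
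$F[x]$ by squaring. Similarly $x'=\sum\mu g_\mu$. Choose a total order on $F$,
to be used in products, and put
\begin{align*}
\rho_1&=\sum_{\lambda,\mu}(1-g_\mu p_\lambda g_\mu)\,g_\mu p_\lambda,\\
\rho_2&=\sum_{\lambda,\mu}\Big(1-\prod_{\nu\neq\lambda}(1-g_\mu p_\nu g_\mu)\Big)
g_\mu p_\lambda .
\end{align*}
These elements are fixed by $\varphi$ and lie in the commutator ideal. We claim
that $x$ and $x'$ commute in any quotient where $\rho_1=\rho_2=0$.

The summands of index $(\lambda,\mu)$ lie in $g_\mu Rp_\lambda$, so they vanish
separately. Fix $g=g_\mu$ and put $a_\lambda=gp_\lambda g$. From $\rho_1$ we
get $a_\lambda^2=a_\lambda$, and from $\rho_2$
\begin{equation}\label{prod}
\prod_{\nu\neq\lambda}(1-a_\nu)\,gp_\lambda=gp_\lambda.
\end{equation}
We show by induction on $\nu$ that $a_\nu p_\lambda=0$ for all
$\lambda\neq\nu$. If this holds for all $\nu'<\nu$, then such an $a_{\nu'}$
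annihilates on the left every $gp_{\nu''}$ and $a_{\nu''}$ with
$\nu''\neq\nu'$. So the factors before $1-a_\nu$ can be deleted from
\eqref{prod}. Multiplying on the left by $a_\nu$ now gives $a_\nu p_\lambda=0$.

It follows that $a_\nu=a_\nu p_\nu$, and this equals $gp_\nu$ because
$\rho_1=0$. Hence $g_\mu p_\nu g_{\mu'}=0$ whenever $\mu\neq\mu'$. So $p_\nu$
commutes with every $g_\mu$, which proves the claim.

Taking all pairs of generators, we obtain at most $2m^2n^2\leq f$ elements
$\rho_k$, fixed by $\varphi$, which generate the commutator ideal. Let
$\rho=\sum\omega_k\rho_k$, with $\omega_k\in F$ linearly independent over
$\mathbb F_2$. Then $\varphi^j(\rho)=\sum\omega_k^{2^j}\rho_k$. By the
non-vanishing of the Moore determinant, each $\rho_k$ is an $F$-linear
combination of the $\varphi^j(\rho)$.
\end{proof}

\section{Construction of a finite quotient}\label{fin}

\subsection{Conjugates of root subgroups}

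Call \emph{edge} a pair of indices $(i,j)$ such that $|i|$ and $|j|$ differ by
$1$. We sort the edges according to the signs of $i$, $j$ and $|i|-|j|$, and
the parity of $i$. This gives $16$ \emph{classes}, and within a class no
absolute value occurs twice.

\begin{prop}\label{roots}
There is an admissible quotient of $\Gamma_1$ of cost $25$ in which, for all
$y\in Y$:
\begin{itemize}
\item[(a)] $[X_{ij},X_{kl}^y]=1$;
\item[(b)] $[X_{ij},X_{ik}^y]=1$;
\item[(c)] $[X_{jk}^x,X_{jl}]=1$, whenever $(i,j)$ is an edge and $x=e_{ij}^y$.
\end{itemize}
\end{prop}

\begin{proof}
Since $\pi_z(y)$ is diagonal, all the requirements below hold after applying
$\pi_z$. Their weights are as needed because $y$ commutes with the $c_i$.

(a) There is a family of $O(\log n)$ subsets $T\subset[n]$ such that, for any
distinct $i,j,k,l\in[n]$, some $T$ contains $i,j$ and neither of $k,l$. Indeed
a random subset serves a given quadruple with probability $1/16$.

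Fix one of the five pairs $(A,B)$, and allot a different $(a,b)$ to each
$(y,T)$. Put $T_1=T\setminus(A\cup B)$ and $T_2=[n]\setminus(T\cup A\cup B)$.
For signs $\epsilon,\epsilon'$ let
$$u(\lambda)=\prod_{i\in\pm T_1}e_{i,\epsilon a}(\lambda),\qquad
v(\mu)=\prod_{k\in\pm T_2}e_{k,\epsilon'b}(\mu)^y.$$
We impose $[u(F),v(F)]=1$ for all $(y,T)$, using one relation for each of the
four choices of signs, and the same $(a,b)$ for all four. Over the five pairs
this takes $20$ relations.

The $c_i$ with $i\in T_1$ centralize $v(F)$, and act through distinct
characters on the factors of the $F$-vector space
$\prod_{i\in\pm T_1}X_{i,\epsilon a}$. So the conjugates of the line $u(F)$
generate this space, which therefore centralizes $v(F)$. Arguing in the same
way with $T_2$, we get $[X_{i,\pm a},X^y_{k,\pm b}]=1$ for $i\in\pm T_1$ and
$k\in\pm T_2$. Since $X_{ij}=[X_{ia},X_{-j,-a}]$, this gives (a) for
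$i,j\in\pm T_1$ and $k,l\in\pm T_2$. Any four absolute values avoid one of the
five sets $A\cup B$, so (a) holds in general.

We now assume (a), and use one more relation for each of the first three pairs
$(A,B)$. Each of these relations carries the $2m+16m$ requirements described
next.

(b) For each $y$ and each sign, let $i$ run through the indices of that sign
with $|i|\notin A\cup B$. Put $u_i(\lambda)=e_{ia}(\lambda)$ and
$v_i(\mu)=e_{ib}(\mu)^y$, and require that $\prod u_i$ commute with
$\prod v_i$. By (a), Lemma \ref{par} applies with $t=c_{|i|}$, and gives
$[X_{ia},X^y_{ib}]=1$. So for each $i$, (b) holds for some pair $(j,k)$. If it
holds for $(j,k)$, then it holds for $(l,k)$, by (a) and
$X_{il}=[X_{ij},X_{jl}]$, and similarly for $(j,l)$. These moves connect all
pairs.

(c) For each $y$ and each class, let $\alpha=(i,j)$ run through the edges of
the class whose absolute values avoid $A\cup B$. With $x=e_{ij}^y$, put
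$u_\alpha(\lambda)=e_{ja}(\lambda)^x$ and $v_\alpha(\mu)=e_{jb}(\mu)$, and
require that $\prod u_\alpha$ commute with $\prod v_\alpha$. By (a), the groups
$\langle X_{ja},X_{jb},x\rangle$ attached to different edges commute.

Let $\zeta=\zeta_{|j|}$ and
$t=h_j(\zeta)h_i(\zeta)^y=(h_j(\zeta)h_i(\zeta))^y$. This element centralizes
$x$. Choose $l\in A\setminus\{a\}$. Since $h_i(\zeta)\in S_{\{|i|,l\}}$, we see
from (a) that $h_i(\zeta)^y$ centralizes $X_{ja}$, $X_{jb}$ and the groups
attached to the other edges. So $t$ centralizes the latter groups, and
multiplies the parameters of $u_\alpha$ and $v_\alpha$ by $\zeta^{-1}$. Lemma
\ref{par} gives $[X_{ja}^x,X_{jb}]=1$. Conjugation by
$W_{[n]\setminus\{|i|,|j|\}}$, which centralizes $x$, gives (c) for this edge.
Every edge avoids one of the three sets $A\cup B$.

The total cost is $2+20+3$.
\end{proof}

\begin{lem}\label{edge}
In this group, for each $y\in Y$ and each edge $(i,j)$, there is a regular
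coordinate $x_{ij}$ on $[n]$ such that $e_{ij}(x_{ij})=e_{ij}^y$.
\end{lem}

\begin{proof}
Put $x=e_{ij}^y$, and write $S^{ij}$ for $S_{[n]\setminus\{|i|,|j|\}}$. By (a)
and (b), $x$ commutes with $S^{ij}$, $X_{ik}$ and $X_{kj}=X_{-j,-k}$. In
particular it is centralized by the stabilizer of $(i,j)$ in $W_{[n]}$. So it
extends to an equivariant family, which satisfies (C1) and the conditions of
regularity. It remains to show that
\begin{equation}\label{goal}
[x,e_{jl}]=x^{w_{jl}}.
\end{equation}
This is the first equality in (C2), and the second is the same statement for
the edge $(-j,-i)$.

Put $u_k(\lambda)=[x,e_{jk}(\lambda)]$. This element commutes with $X_{lk}$ and
$X_{ll'}$, because both entries do, and with $X_{jl}$ by (c). It also commutes
with $X_{lj}$, since conjugation by $X_{lj}$ fixes $x$ and multiplies
$e_{jk}(\lambda)$ by an element of $X_{lk}$. Hence it commutes with $S^{ik}$,
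and with $X_{jk}=[X_{jl},X_{lk}]$. By \eqref{comm}, $u_k$ is then a
homomorphism, and
$$u_k(\lambda)^{e_{kl}}=[x,e_{jl}(\lambda)e_{jk}(\lambda)]
=u_k(\lambda)u_l(\lambda).$$
So $[u_k(\lambda),e_{kl}]=u_l(\lambda)=u_k(\lambda)^{w_{kl}}$. We conjugate
this by $w_{jk}$, which lies in $S^{il}$ and so fixes $u_l(\lambda)$. With
$u(\lambda)=u_k(\lambda)^{w_{jk}}$ we obtain
\begin{equation}\label{u}
[u(\lambda),e_{jl}]=u_l(\lambda)=u(\lambda)^{w_{jl}}.
\end{equation}

In particular $[u(1),e_{jl}]=[x,e_{jl}]$, so $g=xu(1)^{-1}$ commutes with
$e_{jl}$. It commutes with $S^{ij}$ and $X_{lj}$ too, since both $x$ and $u(1)$
do. Therefore it commutes with $X_{j,\pm l}$ and $X_{\pm l,j}$, and so with
$h_j(\zeta)$, where $\zeta=\zeta_{|j|}$.

Now $u(\lambda)^{h_j(\zeta)}=u(\zeta\lambda)$, because $h_k(\zeta)$ centralizes
$x$. Conjugating $x=gu(1)$ by the powers of $h_j(\zeta)$, which commute with
$y$, we get $e_{ij}(\lambda)^y=gu(\lambda)$ for $\lambda\in\langle\zeta\rangle$.
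The homomorphisms $\lambda\mapsto e_{ij}(\lambda)^y$ and $u$ thus agree on the
differences of powers of $\zeta$, hence everywhere by \eqref{span}. So
$x=u(1)$, and \eqref{goal} follows from \eqref{u}.
\end{proof}

\subsection{The algebra attached to one generator}

Fix $y$. If $(i,j)$ and $(k,l)$ are different edges of the same class, then
$e_{ij}^y$ commutes with $e_{kl}^y$, so $x_{ij}$ and $x_{kl}$ are compatible.
A class has at most $5s$ edges. The coordinates $x_{ij}$ can therefore be
arranged in $80$ rows.

By Lemma \ref{impose} (i), one relation makes any two of these rows, equal or
not, compatible, for all $y$ simultaneously. The cost is now $26$. Let $R_y$ be
the ring generated by $F$ and the $x_{ij}$.

\begin{prop}\label{frob}
The field $F$ is central in $R_y$, and $R_y$ is generated over $F$ by elements
$x_1,\dots,x_n$ such that $\varphi(x_i)=x_i^2$ and $\bar x_i=x_i$. Moreover
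$X_{ij}^y\subset e_{ij}(R_y)$ for all $i,j$.
\end{prop}

\begin{proof}
Taking commutators along a chain of edges, we find for every pair $(i,j)$ an
element $x_{ij}\in R_y$ with $e_{ij}^y=e_{ij}(x_{ij})$. These satisfy
$x_{ij}x_{jk}=x_{ik}$ and $\overline{x_{ij}}=x_{-j,-i}$. Conjugating by the
powers of $c_{|i|}$, and using \eqref{torus} and additivity, we get
$e_{ij}(\lambda)^y=e_{ij}(\lambda x_{ij})$. This proves the last assertion.

Let $r=1-x_{il}x_{li}$. Then $x_{ki}r=x_{-k,i}r=0$. So $e_{ij}(r)$ commutes
with $X^y_{\pm k,i}$ and $X^y_{i,\pm k}$, hence with $c_{|i|}^y=c_{|i|}$. By
\eqref{torus} this forces $r=0$. Thus $x_{li}=x_{il}^{-1}$, and
$w_{il}^y=w_{il}(x_{il})$.

Put $x_i=x_{il}x_{l,-i}$. This does not depend on $l$, since
$x_{il}x_{l,-i}=x_{ik}x_{kl}x_{l,-i}=x_{ik}x_{k,-i}$. It follows that
$x_{-i}=x_i^{-1}$ and $\bar x_i=x_{i,-l}x_{-l,-i}=x_i$.

Suppose that $|i|$ and $|j|$ lie in different blocks. By \eqref{w},
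\eqref{weyl} and the defining relation $y^\varphi=ww^y$, we have for all
$r\in R_y$
\begin{equation}\label{act}
e_{ij}(r)^{y^\varphi}=e_{-i,-j}(r)^{w^y}=e_{ij}(x_i\,r\,x_j^{-1}).
\end{equation}
Taking $r=1$ gives $\varphi(x_{ij})=x_ix_j^{-1}$, and therefore
$$\varphi(x_i)=\varphi(x_{ij})\varphi(x_{j,-i})=x_ix_j^{-1}x_jx_i=x_i^2.$$
In particular $x_i^{q-1}=1$. The ring $R'$ generated by $F$ and
$x_1,\dots,x_n$ is stable under $\varphi$. It contains $\varphi(R_y)$, because
$F$ and the $x_{ij}$ with $|i|,|j|$ in different blocks generate $R_y$. As
$\varphi$ has finite order, $R_y=R'$.

Finally $y^\varphi=y^2$ commutes with $c_i$, for $i\in[n]$. Comparing
\eqref{torus} and \eqref{act}, we see that $x_i$ commutes with $\zeta_i$, and
hence with $F=\mathbb F_2[\zeta_i]$.
\end{proof}

Lemma \ref{one} now provides one element in each $R_y$. Since it lies in the
commutator ideal, it is killed by all the $\pi_z$. By Lemma \ref{impose} (ii),
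one relation kills these $m$ elements. The coordinates of $R_y$ which become
trivial form a $\varphi$-stable ideal. So, at cost $27$, each $R_y$ is
commutative. Being generated by solutions of $x^q=x$, it is a finite product of
copies of $F$.

\subsection{Comparison of different generators}

Making all the rings $R_y$ compatible directly by Lemma \ref{impose} would
involve a number of pairs of rows of the order of $d^2s^2$, which is too many.
Instead we compare each $R_y$ with a few of its own conjugates.

\begin{prop}\label{cross}
After adding two more relations, all the elements of $\bigcup_yR_y$ are
pairwise compatible.
\end{prop}

\begin{proof}
For each $y$, cut the list $x_1,\dots,x_n$ of Proposition \ref{frob} into ten
rows of length $s$. Arrange these $10m=400ds$ rows into $400d$ square matrices
$(r_{ij})_{i\in I_9,\,j\in I_{10}}$. To each matrix we attach
$$t_i(\lambda)=\prod_{j\in I_{10}}e_{ij}(\lambda r_{ij}),\qquad
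t=\prod_{i\in I_9}t_i(1).$$
Each $t_i$ is a homomorphism, because the entries of a row lie in a single
$R_y$.

Let $J=I_1\cup\dots\cup I_8$. The element $t$ centralizes $S_J$. So for any
$y$ and any $r\in R_y$, the formula $e_{kl}(r^t)=e_{kl}(r)^t$ defines a
regular coordinate $r^t$ on $J$, with $\pi_z(r^t)=\pi_z(r)$. The map
$r\mapsto r^t$ respects sums, products and constants.

For each pair $(y,t)$ we require that the ten rows generating $R_y$ be
compatible, on $J$, with their ten images under $r\mapsto r^t$. These are
$40000\,dm=O(s)$ pairs of rows, so one relation suffices. Now $R_y$ and
$R_y^t$ lie in a common ring of coordinates on $J$. In this ring consider
$$\rho=1-\sum_pp\,p^t,$$
where $p$ runs through the primitive idempotents of $R_y$. All the $\pi_z$ kill
$\rho$, and a second relation kills these $400dm$ elements. Multiplying
$\rho=0$ by $p$ on the left, or by $p^t$ on the right, we get $p=pp^t=p^t$. As
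the $p$ span $R_y$ over $F$, we conclude that $r^t=r$ for all $r\in R_y$.

Fix $k,l,l'\in I_1$, and let $C$ be the centralizer of $e_{kl}(R_y)$. It
contains $t$, the $c_i$ for $i\in I_9$, and the $e_{jl'}$ for $j\in I_{10}$. We
show by induction on $i$ that $t_i(F)\subset C$. By the induction hypothesis,
$C$ contains $t'=t_i(1)t_{i+1}(1)\cdots$. It therefore contains
$t'^{c_i}t'^{-1}=t_i(\zeta_i^{-1}-1)$ and its conjugates under the powers of
$c_i$, and these generate $t_i(F)$.

So $C$ contains $[t_i(1),e_{jl'}]=e_{il'}(r_{ij})$. This means that every entry
of every matrix is compatible with $R_y$. Together with $F$, these entries
generate all the rings $R_{y'}$, and the proposition follows.
\end{proof}

\subsection{End of the proof}

We have reached cost $29$. By Lemma \ref{ring}, the $R_y$ generate a ring $R$
of coordinates on $[n]$. By Proposition \ref{frob}, $R$ satisfies the
hypotheses of Lemma \ref{one}, and as before one last relation makes it
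commutative. Let $G$ be the resulting admissible group, of cost $30$. In view
of Lemma \ref{count}, the next lemma proves Theorem \ref{main}.

\begin{lem}
There is an integer $N$ such that $G\simeq S^N\rtimes\langle\varphi\rangle$.
\end{lem}

\begin{proof}
The ring $R$ is now a finite product of copies of $F$. The map
$r\mapsto\bar r$ fixes its generators, so it is the identity, and
$e_{ij}(r)=e_{-j,-i}(r)$.

Let $E$ be the subgroup generated by all the $e_{ij}(R)$. It is normalized by
$\varphi$, and contains $S$ and all the $S^y$. So it contains $y^2=ww^y$, and
hence $y$, which has odd order. Since $\pi_z(E)=S$, we have
$G=E\rtimes\langle\varphi\rangle$.

Let $u,v$ be units of $R$. We conjugate the relation $[e_{ij},e_{i,-j}]=1$ by
$w_{il}(u)w_{il}$ and then by $w_{jl}(v)w_{jl}$. By \eqref{weyl} and the
equality $e_{i,-j}(r)=e_{j,-i}(r)$, this gives
$$[e_{ij}(u^{-1}v),\ e_{i,-j}(u^{-1}v^{-1})]=1.$$
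Every pair of units is of this form, because $R^*$ has odd order. Since the
units generate $R$ additively, $e_{ij}(R)$ commutes with $e_{i,-j}(R)$.
Together with Lemma \ref{ring}, this shows that the $e_{ij}(r)$ satisfy all
of Steinberg's relations over $R$.

For a primitive idempotent $p$ of $R$, let $E_p$ be generated by the
$e_{ij}(Fp)$. By Steinberg's theorem it is a quotient of $S$. If $p'$ is
another primitive idempotent, then $pp'=0$, so a root subgroup of $E_p$
commutes with every root subgroup of $E_{p'}$, except perhaps the opposite one.
But $e_{ji}(\lambda p')=[e_{jk}(\lambda p'),e_{ki}(p')]$, so it commutes with
that one too. Thus $E$ is generated by finitely many commuting quotients of the
simple group $S$, and is a direct power of $S$.
\end{proof}

\end{document}
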